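\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Ag}{\mathcal{A}_g}
\newcommand{\Hg}{\mathcal{H}_g}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\cm}{\mathrm{cm}}
\newcommand{\Zar}{\mathrm{Zar}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}

\title[Uniform bounds for CM factors]{Uniform bounds for unlikely intersections with CM factors in $\mathcal{A}_g$}
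\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $g\geq 2$. We prove that the number of points on a Hodge generic complex curve in $\mathcal{A}_g$ at which the abelian variety has a CM isogeny factor is bounded in terms of $g$ and the degree of the curve alone. For $g=2$, this gives the uniform form of the Zilber--Pink conjecture for $E\times\mathrm{CM}$ curves. There is no hypothesis on the boundary, the height or the field of definition.

More generally, we consider a family of subvarieties of $\mathcal{A}_g$ of any dimension. Outside finitely many proper special subvarieties, the number of isogeny classes of unlikely points with a CM factor on any member is at most the number predicted by counting parameters. The proof goes through Pink's conjecture for CM factors in all powers of $\mathcal{A}_g$.
\end{abstract}

\maketitle

\section{Introduction}

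Write $\Ag$ for the coarse moduli space of $g$-dimensional principally polarised abelian varieties, and $A_s$ for the abelian variety attached to a point $s$. An irreducible subvariety is \textbf{Hodge generic} if no proper special subvariety contains it. According to the Zilber--Pink conjecture \cite{Pink}, a Hodge generic curve has only finitely many points on special subvarieties of codimension at least~$2$.

The conjecture for the powers $\Ag^k$ predicts more: the number of these points should be bounded by a function of the degree of the curve. This is a statement about subvarieties of $\Ag^k$ of large dimension, and it does not follow formally from finiteness for each curve. In particular, a bound for Galois orbits on one curve involves the height of that curve, which is unbounded in a family.

We prove the uniform prediction for the special subvarieties along which the abelian variety has a factor with complex multiplication (CM). When $g=2$, these are the special points and the $E\times\mathrm{CM}$ curves of Daw and Orr \cite{DO}. For general $g$, they include the Hecke--facteur families of \cite[\S2.5]{DO}.

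The results are unconditional, but the constants are not effective. We obtain no uniform bound for special subvarieties without a CM factor, such as the quaternionic curves in $\mathcal{A}_2$.

\subsection{Statement of main theorems}

Degrees are measured in a fixed projective embedding, defined over $\Qbar$, of the Baily--Borel compactification of $\Ag$ by modular forms.

\begin{theorem}\label{curves}
Let $g\geq2$ and $\delta\geq1$. There is a constant $C(g,\delta)$ with the following property. If $V\subset\Ag$ is a Hodge generic irreducible complex curve of degree at most $\delta$, then there are at most $C(g,\delta)$ points $s\in V(\C)$ such that $A_s$ has a non-zero abelian subvariety of CM type.
\end{theorem}

Some dependence on $\delta$ is necessary, since every finite set lies on a Hodge generic curve.

We deduce Theorem~\ref{curves} from a more precise statement which holds in every dimension. For $s\in\Ag(\C)$, let $A_s^{\cm}$ be the largest abelian subvariety of $A_s$ of CM type. Put
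\[
e(s)=\dim A_s^{\cm},\qquad c(e)=\tfrac12\,e(2g-e+1).
\]
The point $s$ lies on a special subvariety of codimension $c(e(s))$ along which this CM factor persists. For a variety of dimension $m$ to meet this special subvariety amounts to $c(e(s))-m$ conditions. The next theorem says that a member of a family with $b$ parameters satisfies at most $b$ such conditions in total, once a fixed exceptional set is removed.

\begin{theorem}\label{families}
Let $P$ be a variety of dimension $b$ over $\Qbar$. Let $\cV\subset P\times\Ag$ be a constructible subset defined over $\Qbar$ whose fibres $\cV_t$ have dimension at most $m$. There exist a finite union $Z$ of proper special subvarieties of $\Ag$ and a constant $C$ such that, for every $t\in P(\C)$, the set
\[
\Xi_t=\{s\in\cV_t\setminus Z : c(e(s))>m\}
\]
has the following properties.
\begin{enumerate}
\item $\#\Xi_t\leq C$.
\item If $s_1,\dots,s_k\in\Xi_t$ and the $A_{s_i}$ are pairwise non-isogenous, then
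\[
\sum_{i=1}^k\bigl(c(e(s_i))-m\bigr)\leq b.
\]
\end{enumerate}
\end{theorem}

For a family of curves with $g\geq2$, the points outside $Z$ with a CM factor thus fall into at most $b/(g-1)$ isogeny classes on each member. Through Chow varieties, the theorem applies to all complex subvarieties of bounded degree at once.

\subsection{Alternative statement in terms of abelian schemes}

For an abelian scheme over a curve, only the topology of the base enters the bound.

\begin{theorem}\label{schemes}
Let $U$ be the complement of $r$ points in a smooth connected projective complex curve of genus $q$. Let $\fA\to U$ be a non-isotrivial principally polarised abelian scheme of relative dimension $g\geq2$ with generic Mumford--Tate group $\GSp_{2g}$. The number of $u\in U(\C)$ for which $\fA_u$ has a non-zero abelian subvariety of CM type is bounded in terms of $g$, $q$ and $r$.
\end{theorem}

As an example, take the Jacobians of the pencil $y^2=(x-u)f(x)$, where $f\in\C[x]$ is squarefree of degree $2g\geq 4$. The monodromy is Zariski dense in the symplectic group \cite[Ch.~10]{KS}. So the number of fibres with a CM factor is bounded independently of~$f$. These pencils depend on $2g-2$ parameters. By Theorem~\ref{families}, outside a finite union of proper special subvarieties depending only on $g$, each pencil meets at most two isogeny classes with a CM factor.

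\subsection{Previous results}

Daw and Orr \cite{DO} proved finiteness of the $E\times\mathrm{CM}$ points on a Hodge generic curve in $\mathcal{A}_2$ over $\Qbar$ whose closure meets the zero-dimensional boundary stratum. For other curves they reduced the question to a lower bound for Galois orbits. They later obtained such bounds for curves in $\Ag$ under the same boundary condition \cite{DO2}. In 2026, OpenAI removed the boundary condition in $\mathcal{A}_2$, both for $E\times\mathrm{CM}$ curves \cite{OAI1} and for the remaining special curves \cite{OAI2}. Papas then treated curves in $Y(1)^3$ \cite{Papas}. These theorems concern one curve at a time. The argument of \cite{OAI1} bounds the height of the non-CM factor and applies the period theorem to an auxiliary threefold. Our argument is different and does not use these results.

When the CM factor is the whole abelian variety, the problem is the Andr\'e--Oort conjecture, proved for $\Ag$ by Tsimerman \cite{Tsi}. In that case uniformity is due to Scanlon \cite{Sca}. The principle that Zilber--Pink statements for fibre powers yield uniform bounds is well known. Our count of parameters is modelled on Stoll's conditional argument for rational points on curves \cite[\S2]{Stoll}.

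\subsection{Generalisations}

The uniform bounds come from the following case of Pink's conjecture. Put $\Sigma_e=\{s\in\Ag(\C):e(s)\geq e\}$.

\begin{theorem}\label{products}
Let $1\leq e_1,\dots,e_k\leq g$. Let $W\subset\Ag^k$ be a constructible subset defined over $\Qbar$ with
\[
\dim W<c(e_1)+\dots+c(e_k).
\]
Then $W(\C)\cap(\Sigma_{e_1}\times\dots\times\Sigma_{e_k})$ is contained in a finite union of proper special subvarieties of $\Ag^k$.
\end{theorem}

The height inequality behind this theorem applies to arbitrary abelian subvarieties. It gives an analogue of the gap principle of Dimitrov, Gao and Habegger \cite{DGH}. Let $h^+$ be the maximum of $1$ and the stable Faltings height. For an abelian subvariety $B$ of a principally polarised abelian variety, let $\chi(B)$ be the Euler characteristic of the induced polarisation. Let $h(V)$ be the logarithmic Weil height of the Chow form of $V$.

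\begin{theorem}\label{gap}
Let $g\geq2$ and $\delta\geq1$. There is a constant $C$ with the following property. Let $V\subset\Ag$ be a Hodge generic irreducible curve over $\Qbar$ of degree at most $\delta$. For all but at most $C$ points $s\in V(\Qbar)$, every non-zero abelian subvariety $B\subset A_s$ satisfies
\[
h(V)+h^+(A_s)\leq C\bigl(h^+(B)+\log\chi(B)\bigr).
\]
\end{theorem}

\subsection{Strategy}

An abelian subvariety $B\subset A_s$ defines a point $\Lie B$ of a Grassmann bundle over the moduli space. The height of this point for the Pl\"ucker line bundle is at most $h^+(B)+\frac12\log\chi(B)+O(1)$, as in Bost's treatment of Lie algebras as Hermitian lattices \cite{Bost}. The Pl\"ucker bundle is semipositive, which is an instance of Griffiths' positivity of the Hodge bundle. We compute the directions in which its curvature vanishes, and exclude them with the Ax--Schanuel theorem. The bundle is then big, so the height of $B$ controls that of $A_s$. This use of functional transcendence follows Habegger \cite{Hab} and \cite{DGH}.

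For CM subvarieties, the averaged Colmez formula and the Masser--W\"ustholz estimates turn the height inequality into a lower bound for Galois orbits, as in \cite{Tsi}. We conclude by the Pila--Zannier method in the form of \cite{HP} and \cite{DR}. Every step is carried out in $\Ag^k$, so that the parameters of a family become coordinates of a single fixed variety.

\subsection{Outline of paper}

Section~\ref{s:prelim} fixes notation. Section~\ref{s:ax} gives the consequence of Ax--Schanuel which we use for both heights and counting. The height inequality is proved in section~\ref{s:height}, and the resulting arithmetic bounds in section~\ref{s:galois}. Section~\ref{s:count} proves Theorem~\ref{products}, and section~\ref{s:uniform} deduces the uniform statements.

\section{Preliminaries}\label{s:prelim}

\subsection{Siegel modular varieties}

We regard $\Qbar$ as a subfield of $\C$. Put $n=g(g+1)/2$. Let $\Hg$ be the Siegel upper half-space, $\cF\subset\Hg$ Siegel's fundamental domain, and $\pi\colon\Hg^k\to\Ag^k$ the uniformisation. Zariski closures of subsets of $\Hg^k$ are taken in the affine space of $k$-tuples of symmetric matrices.

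A point $\tau\in\Hg$ with imaginary part $Y$ corresponds to $\C^g/(\Z^g+\tau\Z^g)$. The polarisation gives its Lie algebra $\C^g$ the Hermitian form $z^*Y^{-1}z$, which we call the \textbf{Hodge metric}.

A \textbf{Hecke correspondence} is the image in $\Ag^2$ of $\{(\tau,\gamma\tau):\tau\in\Hg\}$, for some $\gamma\in\GSp_{2g}(\Q)_+$. Its points are isogenous pairs, and the fibres of its two projections have bounded cardinality.

\begin{lemma}\label{goursat}
Every proper special subvariety of $\Ag^k$ is contained in a set $\{s:s_i\in Z\}$ with $Z\subset\Ag$ proper and special, or in a set $\{s:(s_i,s_j)\in T\}$ with $i\neq j$ and $T$ a Hecke correspondence.
\end{lemma}

\begin{proof}
The projections of a special subvariety are special, so we may suppose that its projection to each factor is $\Ag$. Let $H$ be the image of its generic Mumford--Tate group in $\mathrm{PGSp}_{2g}^k$. Then $\Lie H^{\mathrm{der}}$ is a proper subalgebra of $\mathfrak{sp}_{2g}^k$ which surjects onto each factor. Since $\mathfrak{sp}_{2g}$ is simple, Goursat's lemma shows that its image in some pair of factors $i\neq j$ is the graph of an automorphism defined over $\Q$. This automorphism is conjugation by some $\gamma\in\GSp_{2g}(\Q)$. The group $H$ normalises the graph, so its image in these two factors lies in the graph of conjugation by $\gamma$. Hence $\tau_j=\gamma\tau_i$ on the corresponding subdomain of $\Hg^k$.
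\end{proof}

\subsection{CM factors}

Fix $s$, and vary its Hodge structure on the orthogonal complement of $H_1(A_s^{\cm},\Q)$ only. This gives a special subvariety through $s$, of codimension $c(e(s))$, which is contained in $\Sigma_{e(s)}$. So for $e\geq1$ the set $\Sigma_e$ is a union of proper special subvarieties. They are all defined over $\Qbar$.

For complex $g\times e$ matrices $R,R'$ with $R$ of rank $e$, put
\[
\Lambda(R,R')=\{\tau\in\mathrm{M}_g(\C):\tau^t=\tau,\ \tau R=R'\}.
\]
This is either empty or an affine space of dimension
\begin{equation}\label{leafdim}
\tfrac12(g-e)(g-e+1)=n-c(e).
\end{equation}

\subsection{Sparse subvarieties}

Let $I=\{1,\dots,k\}$. For $J\subset I$ and $V\subset\Ag^k$, let $V_J$ be the Zariski closure of the image of $V$ under $\pr_J\colon\Ag^k\to\Ag^J$. In particular $V_\emptyset$ is a point.

\begin{definition}
Let $1\leq e_1,\dots,e_k\leq g$. A closed irreducible subvariety $V\subset\Ag^k$ is \textbf{sparse of type $(e_i)$} if it is defined over $\Qbar$, is Hodge generic, and satisfies
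\begin{equation}\label{sparse}
\dim V-\dim V_J\leq\sum_{i\notin J}c(e_i)\qquad\text{for all }J\subsetneq I.
\end{equation}
It is \textbf{strictly sparse} if all these inequalities are strict.
\end{definition}

\subsection{Heights of subspaces}

Let $A$ be a semistable principally polarised abelian variety over a number field $F$, with N\'eron model $\fA$. For an $F$-subspace $T\subset\Lie A$, give the lattice $T\cap\Lie\fA$ the Hodge metric at each complex embedding and put
\[
\eta(T)=-\frac{\widehat{\deg}\,(T\cap\Lie\fA)}{[F:\Q]}.
\]
This is unchanged by finite extensions of $F$.

\begin{lemma}\label{eta}
If $B\subset A$ is an abelian subvariety, then
\[
\eta(\Lie B)\leq h^+(B)+\tfrac12\log\chi(B)+O_g(1).
\]
\end{lemma}

\begin{proof}
The Lie algebra of the N\'eron model $\mathfrak{B}$ of $B$ is a sublattice of $\Lie B\cap\Lie\fA$. Hence $\eta(\Lie B)$ is at most the normalised degree of $(\det\Lie\mathfrak{B})^\vee$ for the Hodge metric. The period lattice of $B$ has covolume $\chi(B)$ in this metric. So the Faltings norm on top-degree forms is $\chi(B)^{1/2}$ times the Hodge norm, up to a factor depending only on $\dim B$.
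\end{proof}

\section{A consequence of Ax--Schanuel}\label{s:ax}

For an irreducible subvariety $W\subset\Ag^k$, let $\langle W\rangle$ be the smallest weakly special subvariety containing it, and put $\partial(W)=\dim\langle W\rangle-\dim W$. We say that $W\subset V$ is \textbf{weakly optimal} in $V$ if $\partial(W')>\partial(W)$ for every closed irreducible $W'$ with $W\subsetneq W'\subset V$. We use two known results.

The first is the Ax--Schanuel theorem of Mok, Pila and Tsimerman \cite[Theorem~1.1]{MPT}, applied inside $\langle W\rangle$. If $\Omega\subset\Hg^k$ is a connected locally closed complex submanifold and $W$ is the Zariski closure of $\pi(\Omega)$, then
\begin{equation}\label{AS}
\partial(W)\leq\dim\Omega^{\Zar}-\dim\Omega.
\end{equation}

The second is due to Daw and Ren \cite[Proposition~6.3]{DR}, and is unconditional by \cite{MPT}. Given $V$, there are finitely many pre-special subdomains of $\Hg^k$, each with a splitting $X_1\times X_2$ defined over $\Q$, such that for every weakly optimal $W\subset V$ we have $\langle W\rangle=\pi(X_1\times\{x_2\})$ for one of these splittings and some $x_2\in X_2$.

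The splittings of $\Hg^k$ itself come from partitions of $I$. So there is a finite union $Z_V$ of proper special subvarieties such that, if $W$ is weakly optimal in $V$ and $W\not\subset Z_V$, then $\langle W\rangle$ is a fibre of some $\pr_J$.

Suppose that $V$ is Hodge generic and defined over $\Qbar$. Let $V_0$ be the union of $V\cap Z_V$ with the set of points at which, for some $J$, the fibre of $\pr_J|_V$ has local dimension greater than $\dim V-\dim V_J$. This is a proper closed subset of $V$, defined over~$\Qbar$.

\begin{lemma}\label{arc}
Let $\Omega\subset\pi^{-1}(V)$ be an embedded holomorphic disc with $\pi(\Omega)\not\subset V_0$. Then there is $J\subsetneq I$ such that the coordinates $\tau_i$ with $i\in J$ are constant on $\Omega$ and
\[
\dim\Omega^{\Zar}\geq1+n\,\#(I\setminus J)-(\dim V-\dim V_J).
\]
\end{lemma}

\begin{proof}
Let $W_0$ be the Zariski closure of $\pi(\Omega)$. Choose $W$ maximal among the closed irreducible subvarieties with $W_0\subset W\subset V$ and $\partial(W)\leq\partial(W_0)$. It is weakly optimal and is not contained in $V_0$. Hence $\langle W\rangle$ is a fibre of some $\pr_J$, and $\dim W\leq\dim V-\dim V_J$. We have $J\neq I$ because $\dim W\geq1$. The fibres of $\pi$ are discrete, so the coordinates in $J$ are constant on $\Omega$. Finally, \eqref{AS} gives
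\[
n\,\#(I\setminus J)-(\dim V-\dim V_J)\leq\partial(W)\leq\partial(W_0)\leq\dim\Omega^{\Zar}-1.\qedhere
\]
\end{proof}

\section{Height bound for abelian subvarieties}\label{s:height}

\begin{proposition}\label{height}
Let $V\subset\Ag^k$ be sparse of type $(e_i)$. There is a constant $C$ such that, for all $s\in(V\setminus V_0)(\Qbar)$ and all abelian subvarieties $B_i\subset A_{s_i}$ with $\dim B_i=e_i$,
\[
\sum_{i=1}^k h^+(A_{s_i})\leq C\sum_{i=1}^k\bigl(h^+(B_i)+\log\chi(B_i)\bigr).
\]
\end{proposition}

The proof depends on the following local calculation.

\begin{lemma}\label{curvature}
Let $\tau(t)\in\Hg$ and $N(t)\in\mathrm{M}_{g\times e}(\C)$ be holomorphic on a disc, with $N(t)$ of rank $e$ everywhere. Put $Y=\operatorname{Im}\tau$. Then
\[
\varphi=\log\det(N^*Y^{-1}N)
\]
is subharmonic. If $\varphi$ is harmonic, there is a constant $g\times e$ matrix $R$ of rank $e$ such that $\tau(t)R$ is constant and the columns of $N(t)$ and of $Y(t)\overline R$ have the same span for all~$t$.
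\end{lemma}

\begin{proof}
Fix $t_0$ and define $R$ by $\overline R=Y(t_0)^{-1}N(t_0)$. Put $M=R^t\tau\overline R$, which is holomorphic in $t$. Since $\tau$ is symmetric, the positive definite Hermitian matrix $Q=R^tY\overline R$ equals $(M-M^*)/2i$. Therefore
\begin{equation}\label{laplace}
\partial_t\partial_{\bar t}(-\log\det Q)=\tfrac14\tr\bigl(Q^{-1}M'Q^{-1}M'^*\bigr)\geq0,
\end{equation}
where $M'=dM/dt$, and equality holds only where $M'=0$. In particular
\[
\psi=\log\lvert\det(R^tN)\rvert^2-\log\det Q
\]
is subharmonic.

Apply the Cauchy--Schwarz inequality, for the Hodge metric on $\bigwedge^e\C^g$, to the exterior products of the columns of $N$ and of $Y\overline R$. It gives $\psi\leq\varphi$, with equality exactly when the two column spans agree. Equality holds at $t_0$, so $\varphi$ satisfies the sub-mean value inequality there. As $t_0$ is arbitrary, $\varphi$ is subharmonic.

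Suppose that $\varphi$ is harmonic. Then $\psi-\varphi$ is subharmonic and attains its maximum at $t_0$, so $\psi=\varphi$. Hence the column spans agree for all $t$, the matrix $R^tN$ is everywhere invertible, and $\log\det Q$ is harmonic. By \eqref{laplace}, $M$ and $Q$ are constant. The equality of spans gives $N=Y\overline R\,Q^{-1}R^tN$, so
\[
Y\overline R=N(R^tN)^{-1}Q
\]
is holomorphic. Since $2i\,Y\overline R=\tau\overline R-\overline{\tau R}$, both $\tau R$ and its complex conjugate are holomorphic. Thus $\tau R$ is constant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{height}]
Let $V'$ be the preimage of $V$ in the $k$-th power of the fine moduli space with full level $3$ structure. Let $G\to V'$ be the bundle whose points are the tuples $p=(s,T_1,\dots,T_k)$, where $T_i\subset\Lie A_{s_i}$ is a subspace of dimension $e_i$. For $p\in G(\Qbar)$, put
\[
\eta(p)=\sum_i\eta(T_i),\qquad h(p)=\sum_i h^+(A_{s_i}).
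\]
Let $W\subset G$ be a closed irreducible subvariety over $\Qbar$ whose image in $V$ is not contained in $V_0$. We shall prove that
\begin{equation}\label{goal}
h(p)\ll_W\max\{1,\eta(p)\}
\end{equation}
on a dense open subset of $W$. By Noetherian induction, such a bound then holds at all points of $G$ above $V\setminus V_0$. The proposition follows by taking $T_i=\Lie B_i$ and using Lemma~\ref{eta}. We may assume that $\dim W\geq1$.

\medskip
\emph{Step 1: a model.}
By Gabber's lemma \cite[\S1]{Del}, an abelian scheme over a variety over a number field extends, after a proper surjective base change, to a semiabelian scheme over a projective model over the ring of integers. We can make the base change generically finite by passing to a subvariety. After blowing up, we obtain a number field $K$ and an integral projective flat $\mathcal{O}_K$-scheme $\mathcal{W}$ with the following properties.
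\begin{enumerate}
\item The generic fibre $\overline W$ is smooth and geometrically irreducible. It contains a normal crossings divisor $D$ whose complement $U$ has a dominant quasi-finite map to $W$, with image above $V\setminus V_0$.
\item The $k$ abelian schemes on $U$ extend to semiabelian schemes $\fA_i$ on $\mathcal{W}$.
\item The tautological bundles $T_i$ extend to subbundles $\mathcal{T}_i\subset\Lie\fA_i$ with locally free quotients.
\end{enumerate}
For (3), take the closure of the graph of $(T_i)$ in the product of the Grassmann bundles of the $\Lie\fA_i$. Let $L=\bigotimes_i(\det\mathcal{T}_i)^\vee$.

The Hodge metric on $\Lie\fA_i$ has logarithmic singularities along $D$ at every complex embedding. That is, it is bounded above and below by a smooth metric times fixed powers of $1+\lambda_D$, where $\lambda_D\geq0$ is a local height for $D$. (See \cite[Theorem~3.1]{Mum} and \cite[Ch.~V, \S4 and Ch.~VI, \S4]{FC}.) The same is then true of the induced metric on $L$.

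A point $p\in U(F)$ extends to an $\mathcal{O}_F$-point of $\mathcal{W}$, along which $\fA_i$ pulls back to the connected N\'eron model. So $\eta(p)$ is the height of $p$ for $L$ with the Hodge metric. Let $h_L$ be a Weil height for $L$, and let $h_0\geq2$ be a Weil height for an ample bundle on $\overline W$. The average of $\lambda_D(p)$ over the complex embeddings is $O(h_0(p))$. Concavity of the logarithm therefore gives
\begin{equation}\label{compare}
\eta(p)=h_L(p)+O(\log h_0(p)).
\end{equation}
The same argument for $(\det\Lie\fA_i)^\vee$ gives $h(p)\ll h_0(p)$.

\medskip
\emph{Step 2: positivity at a point.}
Let $\Theta$ be the curvature form of $L$ on $U(\C)$. Locally we choose period matrices $\tau_i$ and holomorphic matrices $N_i$ whose columns span $T_i$. Then $\Theta$ has the potential $\sum_i\varphi_i$, where $\varphi_i=\log\det(N_i^*Y_i^{-1}N_i)$. By Lemma~\ref{curvature}, $\Theta$ is semipositive. We claim that it is positive definite at some point.

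Suppose not. On the open set where $\Theta$ has maximal rank, its kernel is a non-zero smooth distribution of complex subspaces. This distribution is integrable because $\Theta$ is closed, and its leaves are complex submanifolds. So there is a non-constant holomorphic disc in $U(\C)$ on which $\Theta$ vanishes. Each $\varphi_i$ is harmonic on this disc.

By Lemma~\ref{curvature}, there are constant matrices $R_i,R_i'$, with $R_i$ of rank $e_i$, such that along the disc $\tau_i\in\Lambda(R_i,R_i')$ and $T_i$ is spanned by the columns of $Y_i\overline R_i$. If all the $\tau_i$ were constant, the $T_i$ would be constant too. This is impossible because $U\to W$ is quasi-finite. So, after shrinking the disc, $(\tau_1,\dots,\tau_k)$ maps it onto an embedded disc $\Omega\subset\pi^{-1}(V\setminus V_0)$.

Take $J$ from Lemma~\ref{arc}. The coordinates in $J$ are constant on $\Omega$, so \eqref{leafdim} gives
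\[
\dim\Omega^{\Zar}\leq\sum_{i\notin J}(n-c(e_i)).
\]
Together with Lemma~\ref{arc}, this yields $\dim V-\dim V_J\geq1+\sum_{i\notin J}c(e_i)$. This contradicts \eqref{sparse} and proves the claim.

\medskip
\emph{Step 3: bigness.}
Work in a small polydisc in $\overline W(\C)$ on which $D$ is given by $z_1\cdots z_r=0$, and let $\varphi$ be the weight of the metric in a frame of $L$. It is plurisubharmonic off $D$. By Step~1, $\varphi+\varepsilon\log|z_1\cdots z_r|$ is bounded above for each $\varepsilon>0$, so it extends plurisubharmonically across $D$. Apply the maximum principle on the distinguished boundary and let $\varepsilon\to0$. This shows that $\varphi$ is bounded above, and hence extends as well.

Thus $c_1(L)$ contains a closed positive current whose absolutely continuous part is $\Theta$. By Step~2, $\int_{U(\C)}\Theta^{\dim W}>0$. The volume of a line bundle is at least this integral \cite[Theorem~1.2]{Bou}, so $L$ is big on $\overline W$.

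A multiple of $L$ is therefore the sum of an ample and an effective divisor. Hence $h_0\ll\max\{1,h_L\}$ on a dense open set. By \eqref{compare}, we get $h_0\ll\max\{1,\eta\}$ there. This proves \eqref{goal}.
\end{proof}

\section{Galois orbits and parameter height bounds}\label{s:galois}

In this section $\kappa$ denotes a positive constant depending only on $g$, whose value may increase from one occurrence to the next. For an endomorphism $\alpha$ of a principally polarised abelian variety, put $\|\alpha\|^2=\tr(\alpha\alpha^\dagger\mid H_1)$, where $\dagger$ is the Rosati involution. Then $\|\alpha\|$ is the Hilbert--Schmidt norm for the Hodge metric on $H_1(A,\R)$.

\begin{lemma}\label{cm}
Let $A$ be a principally polarised abelian variety of dimension $g$ over a number field $F$, with $A[3]\subset A(F)$. Put $M=2[F:\Q]\,h^+(A)$, and suppose that $B=A^{\cm}$ is non-zero.
\begin{enumerate}
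\item The centre of $\End(A)\otimes\Q$ is generated as a $\Q$-algebra by some $\alpha\in\End(A)$ with $\|\alpha\|\ll_g M^\kappa$.
\item For every $\varepsilon>0$, we have $h^+(B)+\log\chi(B)\ll_{g,\varepsilon}M^\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
All endomorphisms of $A$, and hence all its abelian subvarieties, are defined over $F$ \cite{Sil}. The form $\langle x,y\rangle=\tr(xy^\dagger)$ on $\End(A)$ is integral and positive definite. By Masser and W\"ustholz \cite[Theorem and p.~650]{MW}, its discriminant is $\ll M^\kappa$. Minkowski's second theorem then gives a $\Q$-basis $x_1,\dots,x_r\in\End(A)$ with $\|x_i\|\ll M^\kappa$.

The centre is defined by the equations $\langle xx_i-x_ix,x_j\rangle=0$. In the chosen basis these have integer coefficients of size $\ll M^\kappa$. So the centre also has a $\Q$-basis in $\End(A)$ with norms $\ll M^\kappa$. It is a product of number fields, of total degree at most $2g$, and the elements which do not generate it lie on a hypersurface of bounded degree. Hence some combination of the basis with bounded integer coefficients generates it. This proves (1).

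The irreducible factors of the minimal polynomial of $\alpha$ correspond to the isotypic components of $A$. Their roots are algebraic integers of absolute value at most $\|\alpha\|$. Let $f_0$ be the product of the factors belonging to the components which are not of CM type. Then $\beta=f_0(\alpha)$ has image $B$, and $\|\beta\|\ll M^\kappa$. If $\theta$ is the class of the polarisation and $e=\dim B$, then
\[
\chi(B)\leq(\theta^e\cdot B)(\theta^{g-e}\cdot\ker\beta)=(\beta^*\theta)^e\cdot\theta^{g-e}\leq g!\,\|\beta\|^{2e}.
\]
Thus $\log\chi(B)\ll\log M$.

The variety $B$ is isogenous over $F$ to a product $B'$ of simple CM abelian varieties whose endomorphism rings are maximal orders. Each CM field $E$ which occurs is generated by a root of the minimal polynomial of $\alpha$, so $|\operatorname{disc}E|\ll M^\kappa$. A simple CM abelian variety with endomorphism ring $\mathcal{O}_E$ has Faltings height $\ll_{g,\varepsilon}|\operatorname{disc}E|^\varepsilon$. This is Tsimerman's consequence \cite[\S3]{Tsi} of the averaged Colmez formula \cite{AGHM,YZ}. Hence $h^+(B')\ll M^\varepsilon$.

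By the isogeny theorem \cite[Th\'eor\`eme~1.4]{GR}, there is an isogeny $B'\to B$ of degree $\ll([F:\Q]\,h^+(B'))^\kappa$. An isogeny changes the Faltings height by at most half the logarithm of its degree. So $h^+(B)\ll M^\varepsilon$, which proves (2).
\end{proof}

\begin{proposition}\label{parameters}
Let $V\subset\Ag^k$ be sparse of type $(e_i)$, and let $K$ be a number field over which $V$ and $V_0$ are defined. Let $s\in(V\setminus V_0)(\Qbar)$ satisfy $e(s_i)=e_i$ for all $i$, and put $d=[K(s):K]$. The following hold, with implied constants independent of $s$.
\begin{enumerate}
\item $\sum_i h^+(A_{s_i})\ll d$.
\item Let $\tau\in\cF^k$ with $\pi(\tau)=s$. There are $g\times e_i$ matrices $R_i,R_i'$, with $R_i$ of rank $e_i$ and $\tau_iR_i=R_i'$, whose entries are algebraic of degree at most $(2g)!$ and of multiplicative Weil height $\ll d^\kappa$.
\end{enumerate}
\end{proposition}

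\begin{proof}
The $A_{s_i}$ and their $3$-torsion points can be defined over a number field $F$ of degree $\ll d$. Put $h=\sum_ih^+(A_{s_i})$. Apply Proposition~\ref{height} with $B_i=A_{s_i}^{\cm}$, and Lemma~\ref{cm}(2) with $\varepsilon=1/2$. We get $h\ll(dh)^{1/2}$, which proves (1).

Fix $i$ and drop it from the notation. By (1), the endomorphism $\alpha$ of Lemma~\ref{cm} satisfies $\|\alpha\|\ll d^\kappa$. Masser's matrix lemma (see \cite{Aut}) says that the average of $\|\operatorname{Im}\tau_\sigma\|$ over the embeddings $\sigma$ of $F$ is $O_g(h^+(A))$, where $\tau_\sigma\in\cF$ is a period matrix of $A^\sigma$. In particular $\|\operatorname{Im}\tau\|\ll d^2$.

Since $\tau\in\cF$, the matrices $\operatorname{Re}\tau$ and $(\operatorname{Im}\tau)^{-1}$ are bounded. So the Gram matrix of the Hodge metric on $H_1(A,\Z)=\Z^{2g}$ has entries $\ll d^2$. It has determinant~$1$. It follows that $\alpha$ acts on $\Z^{2g}$ by an integer matrix with entries $\ll d^\kappa$.

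Consider the map $H_1(A,\C)=\C^{2g}\to\Lie A$ given by $(x,y)\mapsto x+\tau y$. Its kernel is $\Phi=\{(-\tau y,y):y\in\C^g\}$, and $\Phi\cap H_1(A^{\cm},\C)$ has dimension $e$. Since $\alpha$ generates the centre, $H_1(A^{\cm},\C)$ is a sum of full eigenspaces of $\alpha$. Each of these belongs to one embedding of the CM field of one isotypic component, so it lies in $\Phi$ or in $\overline\Phi$. Therefore
\[
\Phi\cap H_1(A^{\cm},\C)=\ker\prod_{\lambda\in S}(\alpha-\lambda)
\]
for some set $S$ of eigenvalues of $\alpha$.

By Cramer's rule, this kernel has a basis whose entries lie in the splitting field of $\alpha$ and have height $\ll d^\kappa$. Write the basis as the columns of $\binom{-R'}{R}$. These columns are independent and lie in $\Phi$. Hence $R$ has rank $e$ and $\tau R=R'$.
\end{proof}

\section{Proof of Theorem~\ref{products}}\label{s:count}

Definable means definable in $\R_{\mathrm{an},\exp}$. The restriction of $\pi$ to $\cF^k$ is definable \cite{PS}.

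We use the following form of the Pila--Wilkie theorem, due to Habegger and Pila \cite[Corollary~7.2]{HP}. Let $\mathcal{D}\subset\R^a\times\R^{a'}$ be definable, and let $l\geq1$ and $\varepsilon>0$. There is a constant $C$ with the following property. Suppose that, for some $H\geq1$, more than $CH^\varepsilon$ values of $z$ occur in points $(y,z)\in\mathcal{D}$ for which the coordinates of $y$ are algebraic of degree at most $l$ and height at most $H$. Then there is a real analytic path $(y(t),z(t))$ in $\mathcal{D}$, for $0<t<1$, with $y(t)$ semialgebraic and $z(t)$ non-constant.

\begin{proposition}\label{finite}
Let $V\subset\Ag^k$ be strictly sparse of type $(e_i)$. There are only finitely many $s\in(V\setminus V_0)(\Qbar)$ with $e(s_i)=e_i$ for all $i$.
\end{proposition}

\begin{proof}
Take $K$ and $d=[K(s):K]$ as in Proposition~\ref{parameters}. By part (1) of that proposition and the Northcott property of the Faltings height \cite{Fal}, it is enough to bound $d$.

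Identify $\C$ with $\R^2$. Let $\mathcal{D}$ be the definable set of pairs $\bigl((R_i,R_i')_{i\in I},\tau\bigr)$ such that
\[
\tau\in\cF^k\cap\pi^{-1}(V\setminus V_0),\qquad \operatorname{rank}R_i=e_i,\qquad \tau_iR_i=R_i'.
\]
The $d$ conjugates of $s$ over $K$ satisfy the same hypotheses as $s$. By Proposition~\ref{parameters}(2), they give points of $\mathcal{D}$ with $d$ distinct values of $\tau$, whose other coordinates have bounded degree and height $\ll d^\kappa$.

Suppose that $d$ is large. The counting theorem with $\varepsilon=1/(2\kappa)$ gives a real analytic path in $\mathcal{D}$ along which the $R_i$ and $R_i'$ are semialgebraic and $\tau$ is non-constant. Choose $t_0$ with $\tau'(t_0)\neq0$, and extend the matrices $\tau_i$, $R_i$, $R_i'$ holomorphically to a small complex disc around $t_0$. The image of this disc under $\tau$ is an embedded disc $\Omega$.

By the identity theorem, $\Omega\subset\pi^{-1}(V)$ and the equations $\tau_iR_i=R_i'$ still hold. The $R_i$ keep their rank, and $\pi(\Omega)\not\subset V_0$. The entries of $R_i$ and $R_i'$ are algebraic functions of $t$, so the tuple $(R_i,R_i')_i$ stays in a complex algebraic variety of dimension at most~$1$.

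Take $J$ from Lemma~\ref{arc}. The coordinates in $J$ are constant on $\Omega$, and the others lie in the spaces $\Lambda(R_i,R_i')$. By \eqref{leafdim},
\[
\dim\Omega^{\Zar}\leq1+\sum_{i\notin J}(n-c(e_i)).
\]
Lemma~\ref{arc} now gives $\dim V-\dim V_J\geq\sum_{i\notin J}c(e_i)$. This is impossible because $V$ is strictly sparse.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{products}]
Put $\Sigma=\Sigma_{e_1}\times\dots\times\Sigma_{e_k}$. This is a union of subvarieties defined over $\Qbar$, so $W(\C)\cap\Sigma$ and $W(\Qbar)\cap\Sigma$ have the same Zariski closure. Let $V$ be an irreducible component of this closure. It is defined over $\Qbar$. We must show that it is not Hodge generic, so suppose that it is.

The function $c$ is increasing on $\{0,\dots,g\}$. After increasing the $e_i$, we may therefore assume that the points $s\in V(\Qbar)$ with $e(s_i)=e_i$ for all $i$ are dense in $V$. Choose a minimal non-empty subset $I'\subset I$ with
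\[
\dim V_{I'}<\sum_{i\in I'}c(e_i).
\]
For every $J\subsetneq I'$ we have $\dim V_J\geq\sum_{i\in J}c(e_i)$. Subtracting, we see that the Hodge generic variety $V_{I'}\subset\Ag^{I'}$ is strictly sparse of type $(e_i)_{i\in I'}$.

The algebraic points with $e(s_i)=e_i$ for all $i\in I'$ are dense in $V_{I'}$. By Proposition~\ref{finite}, $V_{I'}$ must be a single such point. But this point lies on a proper special subvariety, which is a contradiction.
\end{proof}

\section{Proofs of the uniform bounds}\label{s:uniform}

\begin{proof}[Proof of Theorem~\ref{families}]
Consider the finitely many tuples $(e_1,\dots,e_k)$ with
\[
k\leq b+1,\qquad c(e_i)>m\ \text{ for all }i,\qquad\sum_i(c(e_i)-m)>b.
\]
For each of them, the set $W_k=\bigcup_t\cV_t^k\subset\Ag^k$ is constructible over $\Qbar$, and
\[
\dim W_k\leq b+km<\sum_ic(e_i).
\]
Apply Theorem~\ref{products} and Lemma~\ref{goursat} for each tuple. We obtain a finite union $Z$ of proper special subvarieties of $\Ag$ and a finite union $T$ of Hecke correspondences with the following property: every point of $W_k\cap\prod_i\Sigma_{e_i}$ has a coordinate in $Z$, or has $(s_i,s_j)\in T$ for some $i\neq j$. Enlarge $T$ so that it is symmetric and contains the diagonal.

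Let $s_1,\dots,s_k\in\Xi_t$, where $k$ is now arbitrary, and suppose that $(s_i,s_j)\notin T$ for all $i\neq j$. The numbers $c(e(s_i))-m$ are positive integers. If their sum exceeded $b$, then so would the sum of at most $b+1$ of them, contrary to the choice of $Z$ and $T$. So the sum is at most $b$, and in particular $k\leq b$. This proves (2).

Now choose such a collection of points which is maximal. Every point of $\Xi_t$ is related by $T$ to one of its members. Since the fibres of $T$ have bounded cardinality, (1) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{curves}]
The irreducible curves of degree at most $\delta$ are parametrised by finitely many locally closed subvarieties of Chow varieties, defined over $\Qbar$. Apply Theorem~\ref{families} to each, with $m=1$. If $e(s)\geq1$, then $c(e(s))\geq g>1$. So the number of points of $V\setminus Z$ with a CM factor is bounded in terms of $g$ and $\delta$, for some $Z$ depending only on $g$ and $\delta$.

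Fix finitely many homogeneous equations for $Z$. Since $V$ is Hodge generic, one of them does not vanish on $V$. B\'ezout's theorem then bounds $\#(V\cap Z)$ in terms of $g$ and~$\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{schemes}]
Let $U'\to U$ be a connected \'etale cover which trivialises $\fA[3]$, of degree bounded in terms of $g$. Its genus $q'$ and number of punctures $r'$ are bounded in terms of $g$, $q$ and $r$. The abelian scheme has semistable reduction on the completion of $U'$. By the Arakelov inequality \cite{Fal2}, the degree of its Hodge bundle is bounded in terms of $g$, $q'$ and $r'$.

Let $V$ be the closure of the image of $U'$ in $\Ag$, which is a Hodge generic curve. The degree of the Hodge bundle is a fixed positive multiple of $\deg(U'\to V)\cdot\deg V$. So both factors are bounded, and Theorem~\ref{curves} gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gap}]
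Let $P$ be an irreducible locally closed subvariety of a Chow variety, defined over $\Qbar$, which parametrises irreducible curves $V_t\subset\Ag$ of degree at most $\delta$. By Noetherian induction, it suffices to prove the theorem for $t$ in a dense open subset of $P$. So we may assume that the family is flat and has a Hodge generic member. We may also fix $e=\dim B$.

Put $b=\dim P$, and let $V^{(j)}$ be the closure of $\bigcup_tV_t^j$ in $\Ag^j$. It is irreducible, and it is Hodge generic by Lemma~\ref{goursat}. We always have $\dim V^{(j)}\geq j$. Two distinct members of the family share at most $\delta^2$ points. So for $j>\delta^2$ we have $\dim V^{(j)}=b+j$, and $t$ is given by a rational map on $V^{(j)}$.

Take $k=\delta^2+b+1$. For $\delta^2<j<k$ we have $\dim V^{(k)}-\dim V^{(j)}=k-j$. For $j\leq\delta^2$, this difference is at most $b+k-j\leq2(k-j)$. Since $c(e)\geq2$, the variety $V^{(k)}$ is sparse of type $(e,\dots,e)$.

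The Weil height of a point $s\in\Ag(\Qbar)$ is $O(h^+(A_s))$ \cite{Fal}. Hence $h(V_t)\ll\sum_ih^+(A_{s_i})$ on a dense open subset of $V^{(k)}$. Combining this with Proposition~\ref{height}, we find a proper closed subset $X\subset V^{(k)}$ and a constant $C_1$ such that
\begin{equation}\label{gapsum}
h(V_t)+\sum_ih^+(A_{s_i})\leq C_1\sum_i\bigl(h^+(B_i)+\log\chi(B_i)\bigr)
\end{equation}
for all algebraic $t$, all algebraic $s\in V_t^k\setminus X$ and all $B_i\subset A_{s_i}$ of dimension $e$.

Choose a multihomogeneous form which vanishes on $X$ but not on $V^{(k)}$, and let $a$ be the largest of its degrees. Shrink $P$ so that this form does not vanish identically on any $V_t^k$. By B\'ezout's theorem, applied one coordinate at a time, every subset $\Xi\subset V_t$ with more than $a\delta$ elements satisfies $\Xi^k\not\subset X$.

Let $\Xi$ be the set of $s\in V_t(\Qbar)$ for which some $B\subset A_s$ of dimension $e$ satisfies
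\[
h(V_t)+h^+(A_s)>kC_1\bigl(h^+(B)+\log\chi(B)\bigr).
\]
Adding $k$ such inequalities and dividing by $k$ shows that \eqref{gapsum} fails at every point of $\Xi^k$. Hence $\Xi^k\subset X$, and so $\#\Xi\leq a\delta$.
\end{proof}

\end{document}
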